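\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Op}{\mathrm{Op}_h}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\fr}{\mathrm{free}}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\Hp}{\mathsf H_p}
\newcommand{\lh}{\lvert\log h\rvert}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Diffraction by H\"older densities]{Semiclassical diffraction by H\"older densities: the transition at exponent one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the wave equation on a closed Riemannian manifold with a H\"older continuous density, and show that geometric optics breaks down at the exponent $1/2$. Above this exponent, for every density, most high-frequency waves follow geodesics. At the exponent $1/2$, for almost every log-Gaussian density on a manifold without self-focal points, the time-averaged energy of every high-frequency wave equidistributes, in a time independent of the frequency. Below it, the energy of every high-frequency wave almost surely stays where it is. The geometric control condition undergoes the corresponding transition.
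\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
Let $(X,g)$ be a smooth, closed, connected Riemannian manifold of dimension $n\ge2$, and let $\rho=e^{2\psi}$ be a continuous positive function. We consider the acoustic equation
\begin{equation}\label{wave}
\partial_t^2u+Lu=0,\qquad L=-\rho^{-1}\operatorname{div}(\rho\nabla).
\end{equation}
The operator $L$, defined by its quadratic form on $H^1(X)$, is self-adjoint on $L^2(\rho)=L^2(X,\rho\,dx)$ and has discrete spectrum. Its principal symbol does not involve $\rho$. The rays are therefore the geodesics of $g$, however rough $\rho$ may be, and any departure from them is due to diffraction.

A coefficient with a conormal singularity of H\"older order $\alpha$ diffracts weakly. In the semiclassical setting of Gannot--Wunsch \cite{GW}, the reflected wave is smaller than the incident one by the factor $h^\alpha$. We allow singularities everywhere, and ask at what regularity diffraction ceases to be a correction, and what then replaces the geodesic flow.

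Our first result is deterministic. Put $Q=\sqrt{-\Delta_g}$ and $W=e^\psi Le^{-\psi}$. Both are self-adjoint on $L^2(X,dx)$.

\begin{theo}[Geometric optics above one half]\label{T1}
Let $\psi\in\mathcal C^\alpha(X)$ with $\alpha>1/2$. Then, locally uniformly in $t$,
\begin{equation}\label{HS}
\lambda^{-n}\big\|(e^{-it\sqrt W}-e^{-itQ})1_{[0,\lambda]}(Q)\big\|_{\HS}^2\to0\quad\text{as }\lambda\to\infty.
\end{equation}
For every unit speed geodesic $\gamma:[0,T]\to X$ there are unit vectors $f_k\in L^2(\rho)$ with
\[
\int_0^T\!\!\int_X\dist(x,\gamma(t))^2\,|e^{-it\sqrt L}f_k|^2\rho\,dx\,dt\to0.
\]
\end{theo}

To go further we consider typical densities of a given regularity. Let $e_j$ be a real orthonormal basis with $Qe_j=\mu_je_j$, let $g_j$ be independent standard Gaussians, fix $\kappa>0$ and $\alpha\in(0,1)$, and set
\begin{equation}\label{field}
\psi=\kappa\sum_jg_j\ang{\mu_j}^{-n/2-\alpha}e_j,\qquad\ang\mu=(1+\mu^2)^{1/2}.
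\end{equation}
This is the fractional Gaussian field of Hurst index $\alpha$. For $\beta<\alpha$ its $\mathcal C^\beta$ norm has finite moments of all orders, and its law charges every $\mathcal C^\beta$ neighborhood of every smooth real function. The medium is sampled once and does not depend on the frequency.

For a real $a\in\mathcal C^0(X)$ and a solution of \eqref{wave}, write
\[
E_a(t)=\int_Xa\,(|\partial_tu|^2+|\nabla u|^2)\rho\,dx,
\]
and let $E=E_1$ be the conserved energy. We say that $u$ has \emph{frequency at least $\lambda_0$} if its Cauchy data lie in the range of $1_{[\lambda_0,\infty)}(\sqrt L)$. A \emph{sequence of packets of widths $\varpi_k$} is a sequence of unit vectors $u_k\in L^2(\rho)$ in the range of $1_{[\lambda_k-\varpi_k,\lambda_k+\varpi_k]}(\sqrt L)$, where $\lambda_k\to\infty$.

We call $g$ \emph{non-focal} if, for each $x$, the directions of the geodesics that return to $x$ form a null set in $S^*_xX$. This holds when there are no conjugate points, for instance on flat tori. It also holds for a residual set of metrics on any manifold \cite{SZ}.

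\begin{theo}[Equidistribution at one half]\label{T2}
Let $g$ be non-focal, and let $\psi$ be given by \eqref{field} with $\alpha=1/2$. Almost surely, for every $a\in\mathcal C^0(X)$ and $\delta>0$ there are $T_0,\lambda_0$ such that
\[
\Big|\frac1T\int_0^TE_a(t)\,dt-\frac{E}{\operatorname{Vol}X}\int_Xa\,dx\Big|\le\delta E
\]
for all $T\ge T_0$ and all solutions of frequency at least $\lambda_0$. Moreover, for every sequence of packets of widths $\varpi_k\to0$, the semiclassical measure of $e^\psi u_k$ is the normalized Liouville measure on $S^*X$.
\end{theo}

The theorem applies to \emph{every} wave, including those designed with full knowledge of the medium. No ergodicity is assumed, and the geodesic flow may be integrable or have stable closed orbits. The last assertion contains quantum unique ergodicity for $L$. It is stronger, since for smooth coefficients every closed geodesic carries packets with $\varpi_k\to0$.

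Rougher media do not spread energy faster. They stop it.

\begin{theo}[No propagation below one half]\label{T3}
Let $g$ be any metric, and let $\psi$ be given by \eqref{field} with $0<\alpha<1/2$. Almost surely, for every $a\in\mathcal C^0(X)$ and $T,\delta>0$ there is $\lambda_0$ such that
\[
\sup_{|t|\le T}|E_a(t)-E_a(0)|\le\delta E
\]
for all solutions of frequency at least $\lambda_0$.
\end{theo}

An open set $\omega\subset X$ \emph{observes} \eqref{wave} if there are $T,C$ such that
\begin{equation}\label{obs}
E\le C\int_0^T\!\!\int_\omega|\partial_tu|^2\rho\,dx\,dt
\end{equation}
for all finite energy solutions. This property is dual to exact controllability. Applying Theorem~\ref{T1} to solutions with $\partial_tu=e^{-it\sqrt L}f_k$, we see that for every $\mathcal C^\alpha$ density with $\alpha>1/2$, \eqref{obs} forces each geodesic of length $T$ to meet $\overline\omega$.

\begin{theo}[Observability]\label{T4}
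Let $\psi$ be given by \eqref{field}. The following hold almost surely.
\begin{enumerate}
\item If $\alpha>1/2$, an open set observes \eqref{wave} if and only if it observes the equation with $\rho=1$.
\item If $\alpha=1/2$ and $g$ is non-focal, every nonempty open set observes \eqref{wave}. For every continuous $a\ge0$, $a\not\equiv0$, the solutions of $\partial_t^2u+Lu+a\partial_tu=0$ satisfy $E(t)\le Ce^{-ct}E(0)$ with $c>0$.
\item If $\alpha<1/2$, no open set with $\overline\omega\ne X$ observes \eqref{wave}.
\end{enumerate}
\end{theo}

Thus $1/2$ is the sharp H\"older exponent for the necessity of geometric control. We do not decide the endpoint class $\mathcal C^{1/2}$, which the critical field just fails to reach.

\subsection{A heuristic count}
The following count explains the exponent but is not used in the proofs. A wave of wavelength $h$ crosses $h^{-1}$ cells of size $h$ in unit time. As in the one-dimensional example of \cite{GW}, each cell reflects an amplitude $h^\alpha$. If the reflected energies add, the mean free path is $h^{1-2\alpha}$. It tends to infinity, stays of order one, or tends to zero in the three cases above.

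\subsection{Related work}
Diffraction by conormal coefficients is treated by de Hoop--Uhlmann--Vasy \cite{DUV}, Gannot--Wunsch \cite{GW} and Galkowski--Wunsch \cite{GaW}. For unstructured coefficients of at least Lipschitz regularity, see Smith \cite{Sm} and Rozendaal \cite{Ro}. The link between geodesics and observability goes back to Ralston \cite{Ra}, Rauch--Taylor \cite{RT} and Bardos--Lebeau--Rauch \cite{BLR}. Burq--Dehman--Le Rousseau \cite{BDL} proved that geometric control suffices for $\mathcal C^1$ metrics and densities, and for their small Lipschitz perturbations. Specially constructed H\"older coefficients can trap waves \cite{CZ,MZ,FZ}. On negatively curved surfaces, Dyatlov--Jin--Nonnenmacher \cite{DJN} obtain control from any open set, using times that grow logarithmically with the frequency. Chatterjee--Galkowski \cite{CG} produce quantum unique ergodicity by nonlocal random perturbations.

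The Boltzmann operator that appears below is that of radiative transfer \cite{RPK}. Kinetic limits were proved by Spohn \cite{Sp}, Erd\H os--Yau \cite{EY} and Lukkarinen--Spohn \cite{LS}, for disorder tending to zero and data independent of the disorder. Random matrix methods were applied to the weakly disordered Anderson model by Black--Drogin--Hern\'andez \cite{BDH}. An $\ell^4$ bound on the Green function is central there, and a similar bound enters our Lemma~\ref{reduce}. Yang--Yin \cite{YY} prove quantum unique ergodicity for that model on large discrete tori. Free probability models of disorder appear in Neu--Speicher \cite{NS}.

The new features here are that a single medium on a general manifold is treated at all high frequencies, that Theorems~\ref{T2} and~\ref{T3} hold for all data at once, and that the threshold is identified from both sides.

\subsection{Strategy of proof}
As in \cite{GW}, we split the coefficient at frequency $1/h$. Conjugating away the low frequencies leaves a perturbation of size $h^\alpha$ that is linear in $\psi$ to leading order. Theorem~\ref{T1} follows from a Hilbert--Schmidt bound on this perturbation and an iteration over energy scales.

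For the random medium we replace the $g_j$ by free semicircular variables. A quasimode of this \emph{free model} splits into an outgoing and an incoming part. A commutator argument shows that their defect measures solve stationary Boltzmann equations, whose solutions are rigid. This rigidity is an operator norm bound. We return it to the true operator by a linearization in the manner of Haagerup--Thorbj\o rnsen \cite{HT} and the comparison theorem of Bandeira--Boedihardjo--van Handel \cite{BBH}.

Section~\ref{S2} contains preliminaries, and Section~\ref{S3} proves Theorem~\ref{T1}. Section~\ref{S4} computes the self-energy. Section~\ref{S5} analyzes the free model, and Section~\ref{S6} compares it with the true one. Theorems~\ref{T2}--\ref{T4} are proved in Section~\ref{S7}. Unique continuation is treated in the appendix.

\section{Microlocal and probabilistic preliminaries}\label{S2}

\subsection{Semiclassical notation}
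Throughout, $h\to0$ and
\[
\varepsilon=h^{2\alpha}.
\]
Unlabeled norms are $L^2(dx)$ norms or operator norms, and inner products are linear in the first slot. We write $\Psi_h$ for the semiclassical pseudodifferential operators of order zero \cite{Zw}, and quantize real symbols by self-adjoint operators. Set
\[
J=(1+h^2Q^2)^{-1/2},\qquad P=(h^2Q^2-1)J^2=1-2J^2,\qquad p=\frac{|\xi|^2-1}{|\xi|^2+1}.
\]
On $S^*X=\{p=0\}$ we have $\partial p/\partial|\xi|=1$, and $\Hp$ generates the unit speed geodesic flow. We use the projections
\[
\Pi=1_{[0,2]}(hQ),\qquad\Pi_0=1_{[-\varepsilon^{1/4},\,\varepsilon^{1/4}]}(P),
\]
and the estimates of H\"ormander and Sogge \cite[Chapters 4, 5]{So}:
\begin{equation}\label{sogge}
\sum_{\mu\le\mu_j\le\mu+1}\Big(e_j^2+\frac{|\nabla e_j|^2}{\ang\mu^2}\Big)\lesssim\ang\mu^{n-1},\qquad
\|1_{[\mu,\mu+1]}(Q)\|_{L^2\to L^6}\lesssim\ang\mu^{\frac n3-\frac12}.
\end{equation}

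\subsection{Decomposing the density}
Fix an even $\chi\in\mathcal C_c^\infty((-1,1);[0,1])$ equal to one near $0$. Put $\psi_0=\chi(hQ)\psi$, $\psi_1=\psi-\psi_0$ and $b=h\nabla\psi_0$. For $0<\beta<1$, Littlewood--Paley theory gives
\begin{equation}\label{LP}
\|\psi_1\|_\infty+\|b\|_\infty+\|h^2\Delta\psi_0\|_\infty\lesssim h^\beta\|\psi\|_{\mathcal C^\beta}.
\end{equation}
For $v\in L^2$ let $w=Jv$ and $u=e^{-\psi_0}w$. Define a bounded self-adjoint operator $H$ by
\begin{equation}\label{H}
\ang{Hv,v}=\int(|h\nabla u|^2-|u|^2)\rho\,dx=\int e^{2\psi_1}(|h\nabla w-wb|^2-|w|^2)\,dx.
\end{equation}
Expanding, and integrating by parts in the term linear in $b$, we find
\begin{equation}\label{expand}
H=P+A(\psi)+A^{(2)}(\psi,\psi)+\mathcal O\big(e^{2\|\psi_1\|_\infty}(\|\psi_1\|_\infty+\|b\|_\infty)^3\big),
\end{equation}
where $A$ is linear, $A^{(2)}$ is symmetric bilinear, and
\begin{align*}
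\ang{A(\psi)v,v}&=\int2\psi_1(|h\nabla w|^2-|w|^2)+(h^2\Delta\psi_0)|w|^2,\\
\ang{A^{(2)}(\psi,\psi)v,v}&=\int2\psi_1^2(|h\nabla w|^2-|w|^2)-4\psi_1\Re(\bar w\,b\cdot h\nabla w)+|b|^2|w|^2.
\end{align*}
Choose finitely many real vector fields $Z_l$, $l\ge1$, with $|\nabla w|^2=\sum|Z_lw|^2$. Put $B_0=J$ and $B_l=-ihZ_lJ$. These belong to $\Psi_h$, and
\begin{equation}\label{A}
A(\psi)=\sum_{l\ge0}B_l^*F_lB_l,\qquad F_l=f_l(hQ)\psi,
\end{equation}
where $f_0(s)=-s^2\chi(s)-2(1-\chi(s))$ and $f_l=2(1-\chi)$ for $l\ge1$.

For the field \eqref{field}, define $D=\Pi\,\EE[A^{(2)}(\psi,\psi)]\,\Pi$. There is a real constant $c_0$ such that
\begin{equation}\label{D}
\|D\|\lesssim\varepsilon,\qquad\|(D-\varepsilon c_0)\Pi_0\|=o(\varepsilon).
\end{equation}
Indeed, $\varepsilon^{-1}\EE\psi_1^2$ and $\varepsilon^{-1}\EE|b|^2$ converge uniformly to constants $c_1,c_2$, and $\varepsilon^{-1}\EE[\psi_1b]\to0$. For the part of the covariance smoothly localized to $N^{-1}\le h\mu_j\le N$, this is the leading term of the kernel of a function of $hQ$ on the diagonal. The rest tends to zero as $N\to\infty$ by \eqref{sogge}. Hence $\EE A^{(2)}=\varepsilon(2c_1P+c_2J^2)+o(\varepsilon)$, and $c_0=c_2/2$.

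\subsection{Gaussian series and their free models}
For a Gaussian series of operators $G=\sum g_jG_j$, put
\[
\sigma(G)^2=\max\Big(\Big\|\sum G_j^*G_j\Big\|,\Big\|\sum G_jG_j^*\Big\|\Big),\qquad
\mathsf v(G)=\sup_{\sum|c_j|^2\le1}\Big\|\sum c_jG_j\Big\|_{\HS}.
\]
Both are seminorms. Let $\mathcal F=\bigoplus_{k\ge0}(\ell^2)^{\otimes k}$ be the full Fock space, and let $\ell_j$ be tensor multiplication on the left by the $j$th basis vector. Then $\ell_i^*\ell_j=\delta_{ij}$, and the $\ell_j+\ell_j^*$ form a free semicircular family. The free model of $G$ is
\[
G_\fr=\sum G_j\otimes(\ell_j+\ell_j^*),\qquad\|G_\fr\|\le2\sigma(G).
\]
A deterministic operator $Y$ is identified with $Y\otimes1$.

We use two results about series of $N\times N$ matrices. The first is the noncommutative Khintchine inequality
\begin{equation}\label{NCK}
(\EE\|G\|^q)^{1/q}\le C_q\,\sigma(G)\sqrt{\log 2N}.
\end{equation}
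The second is the theorem of \cite[Section 2.1]{BBH}. If $Y$ and the $G_j$ are self-adjoint and $N\ge2$, then with probability at least $1-e^{-t^2}$,
\begin{equation}\label{BBH}
\operatorname{spec}(Y+G)\subset\operatorname{spec}(Y+G_\fr)+C\big((\mathsf v\sigma)^{1/2}(\log N)^{3/4}+\mathsf vt\big)[-1,1].
\end{equation}
Here $\sigma=\sigma(G)$, $\mathsf v=\mathsf v(G)$, and $C$ is universal. An infinite series of matrices reduces to a finite one by an orthogonal change of the Gaussian variables.

A family of random operators is \emph{negligible} if, for some $c>0$ and every $q$, its norm is $\mathcal O(h^c)$ in $L^q$ of the probability space. Its norm is then at most $h^{c/2}$ with probability $1-\mathcal O(h^\infty)$. A negligible Gaussian series has $\sigma\lesssim h^c$, so its free model is $\mathcal O(h^c)$. Conversely, by \eqref{NCK}, a series of size $N\le h^{-C}$ with $\sigma\lesssim h^c$ is negligible.

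\section{Propagation above the critical exponent}\label{S3}

In this section $\psi\in\mathcal C^\alpha$ is deterministic. We may assume $1/2<\alpha<1$, so that $\varepsilon=o(h)$. Let $R=(1+h^2W)^{-1}$ and $R_0=J^2$. The substitution used in \eqref{H} gives
\[
R=e^{\psi_1}J\big(1+A(\psi)+4J\psi_1J+\mathcal O(\varepsilon)\big)^{-1}Je^{\psi_1}.
\]
Hence $V=R-R_0$ is, up to $\mathcal O(\varepsilon)$, a finite sum of terms $BFB'$ with $B,B'\in\Psi_h$ and $F\in\{\psi_1,h^2\Delta\psi_0\}$. By \eqref{LP},
\begin{equation}\label{Vsize}
\|V\|\lesssim\varepsilon^{1/2},\qquad\|F\|_{L^2}\|F\|_{H^{-1}}\lesssim h\varepsilon.
\end{equation}
Write $r_k=(1+h^2\mu_k^2)^{-1}$ for the eigenvalues of $R_0$.

\begin{lem}\label{band}
For a compact interval $I\subset(0,1)$ and $h\le\tau\le1$,
\[
\sum_{r_j,r_k\in I,\ |r_j-r_k|\le\tau}|\ang{Ve_k,e_j}|^2\lesssim h^{-n}\varepsilon\tau\lh.
\]
\end{lem}

\begin{proof}
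We first prove this with $F$ in place of $V$. Take a Schwartz function $m\ge0$, with $m\ge1$ on $[-3,3]$ and $\hat m$ supported close to $0$. Let $K_\lambda$ be the kernel of $m(Q-\lambda)$, where $\lambda\asymp1/h$, and put $d=\dist(x,y)$. For $d\ge h$, the short time parametrix and stationary phase \cite[Chapters 4, 5]{So} give, modulo $\mathcal O(h^\infty)$,
\[
K_\lambda=\sum_\pm a_\pm e^{\pm i\lambda d},\qquad
|\partial_\lambda^i\nabla_x^ja_\pm|\lesssim h^i(hd)^{-(n-1)/2}d^{-j}.
\]
For all $d$ we have $|\nabla_x^jK_\lambda|\lesssim h^{1-n-j}$, $j=0,1$. With $0\le\chi_1\in\mathcal C_c^\infty((0,\infty))$ and $1\le\eta\lesssim1/h$, define
\[
k(x,y)=\iint\chi_1(h\lambda)\chi_1(h\lambda')\,m\Big(\frac{\lambda-\lambda'}\eta\Big)K_\lambda(x,y)K_{\lambda'}(x,y)\,d\lambda\,d\lambda'.
\]
We claim that
\[
|\nabla_x^jk|\lesssim h^{-n}\eta\,(d+h)^{1-n-j},\qquad j=0,1.
\]
This is immediate for $j=0$ and for $d\le h$. When the gradient falls on a phase $\pm(\lambda-\lambda')d$, integrate by parts once in $\lambda'$, gaining $(\eta d)^{-1}$. When it falls on $\pm(\lambda+\lambda')d$, integrate by parts with $\partial_\lambda+\partial_{\lambda'}$, gaining $h/d$. This proves the claim.

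By Schur's test, $k$ maps $L^2$ to $H^1$ with norm $\lesssim h^{-n}\eta\lh$. So \eqref{Vsize} gives
\[
\iint k(x,y)F(x)F(y)\,dx\,dy\lesssim h^{-n}\varepsilon h\eta\lh.
\]
The left side is a sum of the numbers $|\ang{Fe_k,e_j}|^2$ with nonnegative weights. The weights are bounded below when $|\mu_j-\mu_k|\le\eta$ and $\chi_1=1$ near $h\mu_j,h\mu_k$. Taking $\eta=C\tau/h$ proves the bound for $F$.

To insert $B$ and $B'$, use the norm
\[
\|Y\|_\tau=\|\tau(\operatorname{ad}_{R_0}+i\tau)^{-1}Y\|_{\HS}.
\]
Summing the bound for $F$ dyadically gives $\|\chi_2(R_0)F\chi_2(R_0)\|_\tau^2\lesssim h^{-n}\varepsilon\tau\lh$ for $\chi_2\in\mathcal C_c^\infty((0,1))$. Left and right multiplication by $B\in\Psi_h$ are bounded in this norm, because $[R_0,B]=\mathcal O(h)$ and $\tau\ge h$. If $\chi_2=1$ near $I$, inserting the cutoffs next to $F$ costs $\mathcal O(h^\infty)$. Finally, the $\mathcal O(\varepsilon)$ part of $V$ contributes $\mathcal O(h^{-n}\varepsilon^2)$, and $\varepsilon\le\tau$.
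\end{proof}

Let $\varphi_i$ be an orthonormal eigenbasis of $R$, with eigenvalues $s_i$, and set
\[
m_I(\tau)=h^n\sum_{r_k\in I,\ |s_i-r_k|\le\tau}(s_i-r_k)^2|\ang{e_k,\varphi_i}|^2.
\]
The summand equals $|\ang{Ve_k,\varphi_i}|^2$, so $m_I\lesssim\varepsilon$.

\begin{lem}\label{boot}
For every $\gamma>0$ and every compact interval $I\subset(0,1)$, we have $m_I(\tau)\lesssim h^{-\gamma}\varepsilon\tau$ for $h\le\tau\le1$.
\end{lem}

\begin{proof}
The case $\gamma=1$ is clear. We assume the bound for $\gamma$ and all intervals, and prove it for $2\gamma/3$. Fix $\tau_0>0$ such that the closed $10\tau_0$-neighborhood $I'$ of $I$ lies in $(0,1)$. We may assume $\tau\le\tau_0/16$.

Divide $I$ into intervals $I_l$ of length $\tau$, the last possibly shorter, and let $\hat I_l$ be their $\tau$-neighborhoods. Put
\[
Y_l=1_{\hat I_l}(R)\,V\,1_{I_l}(R_0),\qquad Y=\sum_lY_l.
\]
Then $\|Y_l\|\lesssim\tau$, since $V=R-R_0$. Also $h^{-n}m_I(\tau)\le\|Y\|_{\HS}^2=\ang{V,Y}_{\HS}$. We expand this pairing in the basis $e_k$ and split it according to the size of $|r_j-r_k|$.

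The entries with $|r_j-r_k|\le8\tau$ contribute $\lesssim(h^{-n}\varepsilon\tau\lh)^{1/2}\|Y\|_{\HS}$, by Lemma~\ref{band}.

For $c\in I_l$ we have $\|(R_0-c)1_{\hat I_l}(R)\|\lesssim\varepsilon^{1/2}+\tau\lesssim\tau^{1/2}$. So the entries of $Y$ with $|r_j-r_k|>\tau_0$ have Hilbert--Schmidt norm $\lesssim\tau^{1/2}\|Y\|_{\HS}$. They contribute $\lesssim(h^{-n}\varepsilon\tau)^{1/2}\|Y\|_{\HS}$.

For $8\tau\le t\le\tau_0$, the squares of the entries of $Y$ with $t<|r_j-r_k|\le2t$ sum to at most
\[
C\tau^2\sum_{r_j\in I',\ t/2\le|s_i-r_j|\le4t}|\ang{e_j,\varphi_i}|^2
\lesssim\tau^2t^{-2}h^{-n}m_{I'}(4t)\lesssim h^{-n-\gamma}\varepsilon\tau^2/t.
\]
By Lemma~\ref{band}, they contribute $\lesssim h^{-n-\gamma/2}\varepsilon\tau\lh^{1/2}$.

Summing over dyadic $t$ and absorbing the first two contributions, we obtain $\|Y\|_{\HS}^2\lesssim h^{-n-\gamma/2}\varepsilon\tau\lh^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
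Take $\gamma<2\alpha-1$ in Lemma~\ref{boot}. For fixed $\delta>0$, a dyadic sum gives
\[
h^n\sum_{r_k\in I,\ |s_i-r_k|>\delta h}|\ang{e_k,\varphi_i}|^2\lesssim\delta^{-2}\varepsilon h^{-1-\gamma}\to0.
\]
For the remaining pairs, the eigenvalues of $\sqrt W$ and $Q$ differ by $\mathcal O(\delta)$. Hence
\[
h^n\sum_{r_k\in I}\|(e^{-it\sqrt W}-e^{-itQ})e_k\|^2\to0.
\]
With $h=1/\lambda$ this proves \eqref{HS}, because only $\mathcal O(\delta^n\lambda^n)$ of the $\mu_k$ lie below $\delta\lambda$.

Given the geodesic, let $B$ quantize a nonzero symbol supported within $\delta$ of its initial covector, so that $\|B\|_{\HS}^2\asymp h^{-n}$. Egorov's theorem and \eqref{HS} give
\[
\int_0^T\|\dist(\cdot,\gamma(t))e^{-it\sqrt W}B\|_{\HS}^2\,dt\le(C\delta^2+o(1))\|B\|_{\HS}^2.
\]
The same inequality therefore holds for one of the nonzero vectors $Be_k$. Multiply it by $e^{-\psi}$, normalize, and let $\delta\to0$.
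\end{proof}

\section{The self-energy}\label{S4}

From now on $\psi$ is given by \eqref{field}, and $g$ is non-focal whenever $\alpha=1/2$. Write $A(\psi)=\sum g_jA_j$, and define
\[
S(Y)=\sum_jA_jYA_j,\qquad M_z=(P-\varepsilon z)^{-1}\quad(\Im z>0).
\]

\subsection{Schur multipliers}
For an even function $m$ and $0<r\le1$, let
\[
\cK_{m,r}(Y)=r^n\sum_jm(r\mu_j)\,e_jYe_j.
\]
This multiplies the kernel of $Y$ by that of $r^nm(rQ)$. If $|m|\le\tilde m$, Cauchy--Schwarz gives
\begin{equation}\label{CS}
\|\cK_{m,r}(Y_1YY_2)\|\le\|Y\|\,\|\cK_{\tilde m,r}(Y_1Y_1^*)\|^{1/2}\|\cK_{\tilde m,r}(Y_2^*Y_2)\|^{1/2}.
\end{equation}
In particular, by \eqref{sogge},
\begin{equation}\label{triv}
\|\cK_{m,r}(Y)\|\lesssim\|Y\|\sup_s\ang s^{n+1}|m(s)|.
\end{equation}
Below, $m$ ranges over a bounded set of even $\mathcal C_c^\infty$ functions, $B,B'\in\Psi_h$, and $\phi\in\mathcal C_c^\infty((-\frac12,\frac12);[0,1])$ equals one near $0$.

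\begin{lem}\label{schur}
There is $t_0>0$ such that, uniformly in $0<r\le1$:
\begin{enumerate}
\item $\|\cK_{m,r}(B\phi(P)e^{-itP/h}B')\|\lesssim\ang{t/(r+h)}^{-2}$ for $|t|\le t_0$.
\item If $h\le\tau\le1$ and $|f(s)|\le\tau/(s^2+\tau^2)$, then $\|\cK_{m,r}(Bf(P)B')\|\lesssim1+r/h$.
\item If $\alpha\le1/2$ and $z$ is fixed, then $\|\cK_{m,r}(BM_zB')\|\lesssim1+r/h$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{triv} we may assume $|t|\ge r+h$. The velocity $\partial_\xi p$ does not vanish on $\operatorname{supp}\phi(p)$. Non-stationary phase in the short time parametrix therefore shows that the kernel of $B\phi(P)e^{-itP/h}B'$ is $\mathcal O(h^{-n}|t/h|^{-N})$ where $\dist(x,y)\le c|t|$.

Split $m=m'+m''$, where $\hat m'$ is supported in $[-c|t|/r,c|t|/r]$ and $m''=\mathcal O(|t/r|^{-N})$ in the Schwartz space. For $m''$ use \eqref{triv}. By finite propagation speed, the kernel of $r^nm'(rQ)$ is supported in $\dist(x,y)\le c|t|$, and it is bounded. Schur's test gives $\mathcal O(|t/h|^{n-N})$ for this part.

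(2) The operator $(1-\phi^2)f(P)$ is bounded. Choose an integrable $\Phi\ge(1+s^2)^{-1}$ with $\hat\Phi$ supported in $[-t_0,t_0]$. One may take a multiple of the convolution of $(1+s^2)^{-1}$ with a nonnegative band-limited Schwartz function. By \eqref{CS}, it suffices to treat
\begin{equation}\label{Phi}
B\phi(P)^2\tau^{-1}\Phi(P/\tau)B^*=\frac1{2\pi h}\int\hat\Phi(\tau t/h)B\phi(P)^2e^{itP/h}B^*\,dt.
\end{equation}
Now integrate (1).

(3) The operator $(1-\phi(P))M_z$ is bounded. Let $\vartheta\in\mathcal C_c^\infty((-t_0,t_0))$ equal one near $0$. Split
\[
M_z=\frac ih\int_0^\infty e^{i\varepsilon zt/h}e^{-itP/h}\,dt=M'+M''
\]
by inserting $\vartheta(t)$ and $1-\vartheta(t)$. Part (1) handles $\phi(P)M'$. If $\alpha<1/2$, then $M''=\mathcal O(h^\infty)$. If $\alpha=1/2$, then $M''=h^{-1}f(P/h)$, where $f$ is Schwartz and $\hat f=0$ near $0$, and (2) applies.
\end{proof}

\begin{lem}\label{limit}
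Let $\alpha\le1/2$, let $m$ be fixed, and let $a$ be the principal symbol of $BB'$. Then $\cK_{m,h}(BM_zB')=\Op(q)+o(1)$ in norm, where
\[
q(x,\xi)=(2\pi)^{-n}\int_{T_x^*X}m(|\xi-\xi'|)\frac{a(x,\xi')}{p(x,\xi')-i0}\,d\xi'.
\]
\end{lem}

\begin{proof}
Write $m*a=(2\pi)^{-n}\int m(|\xi-\xi'|)a(x,\xi')\,d\xi'$. Multiplying kernels in local coordinates shows that
\[
\cK_{m,h}(\Op(a))=\Op(m*a)+\mathcal O(h).
\]
This handles $(1-\phi(P))M_z$. In $\phi(P)M'$ substitute $t=hs$. For fixed $s$, the operator $\phi(P)e^{-isP}$ belongs to $\Psi_h$. Lemma~\ref{schur}(1) supplies the majorant $\ang s^{-2}$, so the limiting symbol is
\[
i\int_0^\infty m*(a\phi(p)e^{-isp})\,ds=m*\big(a\phi(p)(p-i0)^{-1}\big).
\]

It remains to show that $M''=h^{-1}f(P/h)$ contributes $o(1)$ when $\alpha=1/2$. We follow the treatment of loops in \cite{SZ}. Fix $\delta>0$. By Lemma~\ref{schur}(2), up to an error $\mathcal O(\delta)$ we may assume that $\hat f$ is supported in $t_1\le|t|\le T$, with $t_1>0$.

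The set of $(x,\theta)\in S^*X$ whose geodesic returns to $x$ at such a time is compact and has null fibers. By Dini's theorem there is $c\in\mathcal C_c^\infty(T^*X;[0,1])$, equal to one near this set, with $\int_{S_x^*X}c^2\le\delta^2$ for all $x$.

By Egorov's theorem, the kernel of $B(1-\Op(c))\phi(P)M''B'$ is $\mathcal O(h^\infty)$ near the diagonal. The kernel of $m(hQ)$ is $\mathcal O(h^\infty)$ away from the diagonal, so this term contributes $\mathcal O(h^\infty)$.

For the term containing $\Op(c)$, use \eqref{CS}. One factor is bounded. The other is the square root of the norm of $\cK_{\tilde m,h}$ applied to \eqref{Phi}, with $\tau=h$ and with $B\,\Op(c)$ in place of $B$. By the dominated convergence argument above, this operator is $\Op(q')+o(1)$ with $|q'|\lesssim\int_{S_x^*X}c^2$. The term is therefore $\mathcal O(\delta)+o(1)$.
\end{proof}

\subsection{The golden rule}
Define the collision operator on $S^*X$ by
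\begin{equation}\label{K}
Ka(x,\theta)=\frac{\pi\kappa^2}{4(2\pi)^n}\int_{S_x^*X}|\theta-\theta'|^{4-n-2\alpha}a(x,\theta')\,d\theta'.
\end{equation}
Its kernel is symmetric, integrable and almost everywhere positive, and $\Gamma=K1$ is a positive constant. We also introduce the weight
\[
\Lambda=(P^2+\zeta^2)^{1/4},\qquad\zeta=\max(h,\varepsilon)\lh^2.
\]

\begin{prop}\label{golden}
For every $\alpha\in(0,1)$,
\begin{equation}\label{Sbounds}
\|S(1)\|\lesssim\varepsilon,\qquad\|S(\Lambda^{-2})\|\lesssim\varepsilon\lh.
\end{equation}
The second bound gains a factor $h^\delta$ if the sum defining $S$ is restricted to $\mu_j\le h^{\delta-1}$, where $0<\delta<1$. If $\alpha\le1/2$, the following also hold, for fixed $z,z'$ in the upper half-plane.
\begin{enumerate}
\item For $B\in\Psi_h$, $S(BM_z)=\mathcal O(\varepsilon)$ and $S(BM_z)-S(M_{z'}B)=o(\varepsilon)$.
\item There is a constant $\Sigma$ with $\Im\Sigma=\Gamma$ such that $(\varepsilon^{-1}S(M_z)-\Sigma)\Pi_0$ and $\Pi_0(\varepsilon^{-1}S(M_z)-\Sigma)$ tend to zero in norm.
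\item Let $v_h$ be bounded in $L^2\otimes\mathcal F$, with $(1-\Pi_0)v_h\to0$ and with semiclassical measure $\nu$. For real $a\in\mathcal C_c^\infty(T^*X)$,
\[
\varepsilon^{-1}\Im\ang{S(\Op(a)M_z)v_h,v_h}\to\int Ka\,d\nu.
\]
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{A},
\[
S(Y)=\kappa^2\sum_{l,l'}B_l^*\Big(\sum_j\ang{\mu_j}^{-n-2\alpha}(f_lf_{l'})(h\mu_j)\,e_jB_lYB_{l'}^*e_j\Big)B_{l'}.
\]
Insert a smooth dyadic partition of unity in $\mu_j$. Since $|(s\partial_s)^kf_l|\lesssim\min(1,s^2)$, the piece with $\ang{\mu_j}\asymp1/r$ is a finite sum of terms
\[
r^{2\alpha}\min(1,h/r)^4\,B_l^*\cK_{m,r}(B_lYB_{l'}^*)B_{l'},
\]
with $m$ in a bounded set. For bounded $Y$, and for $Y$ as in Lemma~\ref{schur}(2) or (3), its norm is at most a constant times
\begin{equation}\label{dyadic}
\varepsilon\min\big((r/h)^{2\alpha},(h/r)^{3-2\alpha}\big).
\end{equation}
This is summable in $r$. We have $\Lambda^{-2}\lesssim\sum_\tau\tau(P^2+\tau^2)^{-1}$, with dyadic $\tau\in[\zeta,1]$, and $S$ preserves order. This proves \eqref{Sbounds} and its restricted version.

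Let $S_N$ be $S$ with a smooth cutoff $\beta_N(h\mu_j)$ inserted, where $0\le\beta_N\le1$ equals one on $[1/N,N]$ and is supported in $[1/2N,2N]$. We choose $(s\partial_s)^k\beta_N$ bounded uniformly in $N$. By \eqref{dyadic}, replacing $S$ by $S_N$ in (1)--(3) costs $\mathcal O(\varepsilon N^{-c})$.

Let $B$ have symbol $a$. By Lemma~\ref{limit}, both $\varepsilon^{-1}S_N(BM_z)$ and $\varepsilon^{-1}S_N(M_{z'}B)$ equal $\Op(q_N)+o(1)$, where, with $s=|\xi-\xi'|$,
\[
q_N=\frac{\kappa^2}{(2\pi)^n}\int\frac{\beta_N(s)}{s^{n+2\alpha}}\,
\frac{(f_0(s)+f_1(s)\,\xi\cdot\xi')^2}{(1+|\xi|^2)(1+|\xi'|^2)}\,\frac{a(x,\xi')}{p(x,\xi')-i0}\,d\xi'.
\]
This proves (1).

If $|\xi|=|\xi'|=1$, then $\xi\cdot\xi'=1-s^2/2$, and so $f_0(s)+f_1(s)\,\xi\cdot\xi'=-s^2$. Hence for real $a$ we have $\Im q_N\to Ka$ uniformly on $S^*X$. This proves (3).

For $a=1$, rotation invariance shows that $q_N$ is a constant $\Sigma_N$ on $S^*X$. So $q_N-\Sigma_N$ is divisible by $p$, and (2) holds for $S_N$ and $\Sigma_N$. By Weyl's law $\Pi_0\ne0$ for small $h$. Therefore $|\Sigma_N-\Sigma_{N'}|\lesssim N^{-c}$ for $N'>N$, and we take $\Sigma=\lim\Sigma_N$.
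\end{proof}

\section{Quasimodes of the free model}\label{S5}

In this section $\alpha\le1/2$. On $L^2\otimes\mathcal F$ put
\[
\cA=\sum_jA_j\otimes\ell_j,\qquad H_\fr=P+D+\cA+\cA^*.
\]
For every bounded $Y$ on $L^2$ we have
\begin{equation}\label{cuntz}
\cA^*Y\cA=S(Y).
\end{equation}
In particular $\|\cA\|\lesssim\varepsilon^{1/2}$.

We call a real $a\in\mathcal C_c^\infty(T^*X)$ a \emph{null symbol} in the following cases. For $\alpha=1/2$, its Liouville average over $S^*X$ is zero. For $\alpha<1/2$, it equals $\xi(Z)$ on $S^*X$, for some smooth real vector field $Z$.

\begin{prop}\label{rigid}
Suppose that $\|u\|\le1$ and $\|H_\fr u\|=o(\varepsilon)$ along a sequence $h\to0$. Then $\ang{\Op(a)u,u}\to0$ for every null symbol $a$.
\end{prop}

We write $v\approx v'$ if $\|v-v'\|\to0$, and pass to subsequences freely. Since $\|Pu\|\lesssim\varepsilon^{1/2}$, we have $u\approx\Pi_0u$. By \eqref{D},
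\begin{equation}\label{eqn}
(P+\varepsilon c_0+\cA+\cA^*)u=\varepsilon f,\qquad f\approx0.
\end{equation}
Fix $z=\Sigma-c_0$, so that $\Im z=\Gamma$, and set
\[
M=M_z,\qquad T_+=M\cA,\qquad T_-=M^*\cA.
\]
By \eqref{cuntz}, $T_\pm^*T_\pm=S(M^*M)=\Im S(M)/(\varepsilon\Gamma)$. So Proposition~\ref{golden} shows that $T_\pm$ are bounded, and
\begin{equation}\label{isom}
\|(T_\pm^*T_\pm-1)\Pi_0\|\to0,\qquad\|(1-\Pi_0)T_\pm\|\lesssim\varepsilon^{1/4}.
\end{equation}

\begin{lem}[Outgoing and incoming parts]\label{split}
There is a decomposition $u=u_++u_-$ with $u_\pm$ bounded and
\[
u_\pm\approx\Pi_0u_\pm\approx-T_\pm u_\pm.
\]
\end{lem}

\begin{proof}
We first show that $y=\varepsilon^{-1}\cA^*u$ is bounded. Apply $\cA^*M_{iN}$ to \eqref{eqn}, with $N>0$, to get
\[
y=\cA^*M_{iN}\big(f-(c_0+iN)u-y\big)-\varepsilon^{-1}S(M_{iN})u.
\]
By Proposition~\ref{golden}(1), $S(M_{iN})=S(M_i)+o(\varepsilon)$. Hence
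\[
\|\cA^*M_{iN}\|^2=\frac{\|\Im S(M_{iN})\|}{N\varepsilon}\le\frac14
\]
for $N$ large and then $h$ small. So $y$ is bounded.

Now define
\[
u_+=\frac{(P-\varepsilon\bar z+\cA)u}{2i\varepsilon\Gamma},\qquad
u_-=-\frac{(P-\varepsilon z+\cA)u}{2i\varepsilon\Gamma}.
\]
Their sum is $u$, and they are bounded by \eqref{eqn} and the bound on $y$. By \eqref{cuntz} and Proposition~\ref{golden}(2),
\[
(1+\cA^*M)(M^{-1}+\cA)u=\varepsilon f+(S(M)-\varepsilon\Sigma)u=o(\varepsilon).
\]
The same holds with $M^*$ and $\bar\Sigma$. Thus $u_\pm\approx-T_\pm^*u_\pm$.

Let $v=\Pi_0u_\pm$. By \eqref{isom} we have $u_\pm\approx-T_\pm^*v$ and $\|T_\pm v\|=\|v\|+o(1)$. It follows that
\[
\|T_\pm v+v\|^2=2\|v\|^2+2\Re\ang{v,T_\pm^*v}+o(1)=o(1).
\]
Therefore $u_\pm\approx-T_\pm^*v\approx T_\pm^*T_\pm v\approx v$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigid}]
Let $\nu_\pm$ be the semiclassical measures of $u_\pm$. They are carried by $S^*X$. Put $\iota=\lim h/\varepsilon$, which is $1$ for $\alpha=1/2$ and $0$ for $\alpha<1/2$. In the first two steps $B=\Op(a)$, with $a\in\mathcal C_c^\infty(T^*X)$ real and otherwise arbitrary.

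\emph{The two parts do not interfere.} Fix $\delta>0$, and let $v=M_{z+i\delta}\cA u_+$ and $v'=M^*\cA u_-$. By \eqref{cuntz} and Proposition~\ref{golden}(1),
\begin{align*}
\ang{([P,B]+i\delta\varepsilon B)v,v'}
&=\ang{Bv,\cA u_-}-\ang{B\cA u_+,v'}\\
&=\ang{(S(BM_{z+i\delta})-S(MB))u_+,u_-}=o(\varepsilon).
\end{align*}
So the joint semiclassical measure $\nu'$ of $(v,v')$ satisfies $\int(\delta a-\iota\Hp a)\,d\nu'=0$. This gives
\[
\int a\circ\exp(\iota t\Hp)\,d\nu'=e^{\delta t}\int a\,d\nu'.
\]
The left side is bounded in $t$, so $\nu'=0$. The resolvent identity gives $\|v-T_+u_+\|\lesssim\delta$. Letting $\delta\to0$ and using Lemma~\ref{split}, we find $\ang{Bu_+,u_-}\to0$. Hence $u$ has semiclassical measure $\nu_++\nu_-$.

\emph{The Boltzmann equations.} Let $v=T_+u_+\approx-u_+$, so that $(P-\varepsilon z)v=\cA u_+$. Then
\[
\ang{Bv,(P-\varepsilon z)v}=\ang{S(BM)u_+,u_+}.
\]
The imaginary part of the left side is $\frac1{2i}\ang{[P,B]v,v}+\varepsilon\Gamma\ang{Bv,v}$. Divide by $\varepsilon$ and apply Proposition~\ref{golden}(3). For $u_-$ argue in the same way, using $S(BM^*)=S(MB)^*$. The result is
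\begin{equation}\label{boltz}
\int\big(\pm\iota\Hp a+2(K-\Gamma)a\big)\,d\nu_\pm=0.
\end{equation}

\emph{The case $\alpha<1/2$.} By rotation invariance, $K$ multiplies the function $\xi(Z)$ by a constant $\Gamma'$. This constant is the integral of the kernel of $K$ against $\theta\cdot\theta'$, so $\Gamma'<\Gamma$. Since $\iota=0$, \eqref{boltz} gives $\int\xi(Z)\,d\nu_\pm=0$.

\emph{The case $\alpha=1/2$.} We show that $\nu=\nu_\pm$ is a multiple of Liouville measure. The operators
\[
\mathcal M=K/\Gamma,\qquad\mathcal Ra=2\Gamma\int_0^\infty e^{-2\Gamma t}a\circ\exp(\pm t\Hp)\,dt
\]
are Markov operators that preserve Liouville measure. Applying \eqref{boltz} to truncations of the last integral shows that $\nu$ is invariant under $\mathcal{MR}$.

Let $U\subset S^*X$ be a Borel set of Liouville measure zero. Then $\mathcal R1_U=0$ almost everywhere, so $\mathcal{MR}1_U$ vanishes off the fibers over a null set $U'\subset X$. For every $x$, the set $\exp_x^{-1}(U')$ is null, because conjugate times along a geodesic are discrete. Hence $(\mathcal{MR})^21_U=0$ everywhere, and $\nu(U)=0$.

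So $\nu$ has an integrable density $F$, and $F=\mathcal R^*\mathcal MF$. Jensen's inequality for the strictly convex function $\ang\cdot$ gives
\[
\int\ang F\le\int\ang{\mathcal MF}\le\int\ang F.
\]
Since the kernel of $K$ is positive, equality forces $F$ to be constant on almost every fiber. Then \eqref{boltz} reduces to $\Hp F=0$. As $F$ depends only on $x$ and $X$ is connected, $F$ is constant.
\end{proof}

\section{Comparison with the free model}\label{S6}

\subsection{Reduction to a Gaussian matrix}
The next lemma holds for all $\alpha\in(0,1)$. Note that by \eqref{Sbounds},
\begin{equation}\label{sigma}
\sigma(\Lambda^{-1}A(\psi)\Lambda^{-1})^2\lesssim\varepsilon\lh/\zeta\to0.
\end{equation}

\begin{lem}\label{reduce}
There are $N,c>0$ and a self-adjoint Gaussian series $G$ on the range of $\Pi_1=1_{[0,h^{-N}]}(Q)$, with $\mathsf v(G)\lesssim h^c$, such that
\[
\Lambda^{-1}A(\psi)\Lambda^{-1}-G\qquad\text{and}\qquad\Lambda^{-1}(H-P-D)\Lambda^{-1}-G
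\]
are negligible.
\end{lem}

\begin{proof}
\emph{Weighted kernels.} Put $\Xi_l=B_l\Lambda^{-1}\Pi$, and let $\Theta_l(x,y)$ be the kernel of $\Xi_l\Xi_l^*$. Decompose the spectrum of $Q$ into unit intervals. Since $\sum_{0\le k\le2/h}(hk+\zeta)^{-1}\lesssim\lh/h$, \eqref{sogge} gives
\begin{equation}\label{Xi}
\|\Xi_l\|^2\lesssim\varepsilon^{-1},\qquad\Theta_l(x,x)\lesssim h^{-n}\lh,\qquad
\|\Xi_l\|_{L^2\to L^6}^2\lesssim h^{-2n/3}\lh.
\end{equation}
Here we used that $B_l$, smoothly cut off to bounded $hQ$, is uniformly bounded on $L^6$. Now $\Theta_l(\cdot,x)=\Xi_l\Xi_l^*\delta_x$ and $\|f\|_4^4\le\|f\|_2\|f\|_6^3$. Hence
\begin{equation}\label{L4}
\int|\Theta_l(x,y)|^4\,dy\lesssim\varepsilon^{-1/2}h^{-3n}\lh^4.
\end{equation}

\emph{Truncation.} The block of $\Lambda^{-1}A(\psi)\Lambda^{-1}$ with $1-\Pi$ on both sides is negligible by \eqref{LP}. The operator $A(\psi)\Pi$ maps $L^2$ to $H^{\alpha/4}$ with norm at most $h^{-C}\|\psi\|_{\mathcal C^{\alpha/2}}$. So the blocks between $\Pi$ and $1-\Pi_1$ are negligible if $N$ is large. Three blocks remain, all of polynomial size.

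Let $\delta=\alpha/(8(n+2))$, and split $\psi=\psi^\flat+\psi^\sharp$ with $\psi^\flat=\chi(h^{1-\delta}Q)\psi$. The contribution of $\psi^\flat$ to the remaining blocks is negligible, by the restricted form of \eqref{Sbounds} and by \eqref{NCK}. The covariance operator of $\psi^\sharp$ is bounded by a constant times
\[
\varrho=\varepsilon h^{n-\alpha/8}.
\]
The same is true of the image of $\psi^\sharp$ under any uniformly bounded operator, in particular of $F=f_l(hQ)\psi^\sharp$.

\emph{The parameter $\mathsf v$.} The two off-diagonal blocks consist of terms $\Xi_l^*FY$ with $\|Y\|\lesssim1$, and their adjoints. For a function $f$ we have $\|\Xi_l^*fY\|_{\HS}^2\lesssim\int|f|^2\Theta_l(x,x)\,dx$. So these terms have
\[
\mathsf v^2\lesssim\varrho h^{-n}\lh\lesssim h^\alpha.
\]

For the diagonal block, $\|\Xi_l^*f\Xi_l\|_{\HS}^2=\ang{\mathcal Tf,f}$, where $\mathcal T\ge0$ has kernel $|\Theta_l(x,y)|^2$. Put $\tau=\varepsilon^{-1}h^{-n+\alpha/4}$, and split $F=F'+F''$ with $F''=1_{(\tau,\infty)}(\mathcal T)F$. Then
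\[
\mathsf v(\Xi_l^*F'\Xi_l)^2\lesssim\varrho\tau=h^{\alpha/8}.
\]
Since $1_{(\tau,\infty)}(\mathcal T)\le\tau^{-2}\mathcal T^2$, \eqref{L4} gives
\[
\EE F''(x)^2\lesssim\varrho\tau^{-2}\int|\Theta_l(x,y)|^4\,dy\lesssim\varepsilon^2h^{3\alpha/8}\lh^4.
\]
Therefore
\[
\sigma(\Xi_l^*F''\Xi_l)^2\le\|\Xi_l\|^4\sup_x\EE F''(x)^2\lesssim h^{\alpha/4},
\]
and this term is negligible. We let $G$ be the sum of the terms that have not been discarded. This proves the first assertion.

\emph{The nonlinear terms.} Since $\|\Lambda^{-1}\|^2\le\varepsilon^{-1}$, \eqref{LP} shows that the weighted remainder in \eqref{expand} is negligible. So are the weighted blocks of $A^{(2)}$ with $1-\Pi$ on at least one side. It remains to treat $\Lambda^{-1}\Pi(A^{(2)}-\EE A^{(2)})\Pi\Lambda^{-1}$.

Let $\psi'$ be an independent copy of $\psi$. By Jensen's inequality we may replace $A^{(2)}-\EE A^{(2)}$ by $A^{(2)}(\psi,\psi)-A^{(2)}(\psi',\psi')$, which has the law of $2A^{(2)}(\psi,\psi')$. We are left with terms $\Xi_l^*F\tilde F\Xi_{l'}$. Here $F$ is $\psi_1$ or some $hZ_k\psi_0$, and $\tilde F$ is formed likewise from $\psi'$.

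The part of $F$ coming from $\psi^\flat$ is bounded by $Ch^{\beta+\delta(1-\beta)}\|\psi\|_{\mathcal C^\beta}$. Taking $\beta$ close to $\alpha$ shows that its contribution is negligible. For the part coming from $\psi^\sharp$, condition on $\psi'$. The field $F\tilde F$ is then Gaussian, with covariance $\lesssim\varrho\|\tilde F\|_\infty^2$. Hence, for every $w\in L^2$,
\[
\EE_\psi\|\Xi_l^*F\tilde Fw\|^2\lesssim\varrho\|\tilde F\|_\infty^2\int|w|^2\Theta_l(x,x)\,dx.
\]
By \eqref{Xi}, the conditional value of $\sigma^2$ is $\lesssim h^{-\alpha/8}\lh\,\|\tilde F\|_\infty^2$. Now \eqref{NCK} and \eqref{LP} finish the proof.
\end{proof}

\subsection{Linearization}
Let $\alpha\le1/2$, and let $a$ be a null symbol with $\sup|a|<1$. Put $B=2+\Pi\Op(a)\Pi$, so that $1\le B\le3$ for small $h$. For $\eta>0$ define
\[
\mathcal N_\eta(H)=\|\eta^2(H+i\eta)^{-1}B(H-i\eta)^{-1}\|,
\]
and define $\mathcal N_\eta(H_\fr)$ in the same way.

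\begin{prop}\label{transfer}
For every $\delta>0$ there is $\tau>0$ such that $\mathcal N_{\tau\varepsilon}(H)\le2+2\delta$ with probability $1-\mathcal O(h^\infty)$.
\end{prop}

\begin{proof}
The number $\mathcal N_\eta(H_\fr)$ is the supremum of $\ang{Bu,u}$ over $u=\eta(H_\fr-i\eta)^{-1}w$ with $\|w\|=1$. These vectors satisfy $\|u\|\le1$ and $\|H_\fr u\|\le\eta$. By Proposition~\ref{rigid}, arguing by contradiction, there is $\tau>0$ such that $\mathcal N_\eta(H_\fr)\le2+\delta$ for $\eta=\tau\varepsilon$ and all small $h$.

For $2+2\delta\le s\le3$, consider the self-adjoint operator
\[
Y_s(H)=\begin{pmatrix}-\eta B/s&H+i\eta\\H-i\eta&-\eta\end{pmatrix}.
\]
Eliminating the first unknown shows that $Y_s(H)$ is invertible exactly when $s$ lies outside the spectrum of $\eta^2(H+i\eta)^{-1}B(H-i\eta)^{-1}$. The same elimination shows that $Y=Y_s(H_\fr)$ satisfies $\|Y^{-1}\|\lesssim\varepsilon^{-1}$.

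We now insert the weights. Let $Y_0$ have zero diagonal and off-diagonal entries $H_\fr\pm i\zeta$. The operators $\Lambda^{-1}(P\pm i\zeta)\Lambda^{-1}$ are unitary, so \eqref{D} and \eqref{sigma} give $\|\Lambda Y_0^{-1}\Lambda\|\le2$. With $U=Y-Y_0=\mathcal O(\zeta)$, we have
\[
Y^{-1}=Y_0^{-1}-Y_0^{-1}UY_0^{-1}+Y_0^{-1}UY^{-1}UY_0^{-1}.
\]
Since $\|\Lambda^{-1}\|^2\le\zeta^{-1}$, this gives $\|\Lambda Y^{-1}\Lambda\|\lesssim\zeta/\varepsilon=\lh^2$. Thus the spectrum of $\Lambda^{-1}Y_s(H_\fr)\Lambda^{-1}$ is at distance $\gtrsim\lh^{-2}$ from zero.

By Lemma~\ref{reduce}, we may replace $\Lambda^{-1}H_\fr\Lambda^{-1}$ and $\Lambda^{-1}H\Lambda^{-1}$ by $\Lambda^{-1}(P+D)\Lambda^{-1}$ plus $G_\fr$ and $G$, respectively. With probability $1-\mathcal O(h^\infty)$, the errors are bounded by a positive power of $h$. The resulting operators commute with $\Pi_1$, and on the range of $1-\Pi_1$ they have the same spectrum.

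On the range of $\Pi_1$, apply \eqref{BBH} with $t=h^{-c/2}$. Since $\mathsf v(G)\lesssim h^c$ and $\sigma(G)\lesssim1$, the error there is again a positive power of $h$. So with probability $1-\mathcal O(h^\infty)$, the spectrum of $\Lambda^{-1}Y_s(H)\Lambda^{-1}$ is at distance $\gtrsim\lh^{-2}$ from zero.

This operator is uniformly Lipschitz in $s$. A union bound over a net of spacing $h$ therefore shows that $Y_s(H)$ is invertible for all $s\in[2+2\delta,3]$. Since $\mathcal N_\eta(H)\le3$ belongs to the spectrum of the positive operator that defines it, the result follows.
\end{proof}

\section{Equidistribution, freezing and control}\label{S7}

\subsection{Packets}
Let $u_k$ be a sequence of packets of widths $\varpi_k=o(\lambda_k)$. Choose $h=h_k$ in the set $\{j^{-1/2}:j\in\mathbb N\}$ with $|h^{-1}-\lambda_k|\lesssim h$. Put $w_k=e^{\psi_0}u_k$ and $v_k=J^{-1}w_k$. By \eqref{LP} and \eqref{H},
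\begin{equation}\label{packet}
\|v_k\|\asymp1,\quad\|Hv_k\|\lesssim h\varpi_k+h^2,\quad e^\psi u_k\approx w_k,\quad e^\psi h\nabla u_k\approx h\nabla w_k.
\end{equation}
Also $Pv_k\to0$, so $w_k\approx v_k/\sqrt2$. Any semiclassical measure $\nu$ of $e^\psi u_k$ is thus a probability measure on $S^*X$.

\begin{prop}\label{packets}
Let $\alpha\le1/2$. Almost surely, for every sequence of packets of widths $\varpi_k=o(\lambda_k^{1-2\alpha})$, every such measure $\nu$ annihilates all null symbols.
\end{prop}

\begin{proof}
Take a countable family of null symbols that is symmetric under $a\mapsto-a$ and uniformly dense among those with $\sup|a|<1$. By the Borel--Cantelli lemma, almost surely the conclusion of Proposition~\ref{transfer} holds for each of them, each rational $\delta>0$, and all small $h=j^{-1/2}$.

By \eqref{packet}, $\|Hv_k\|=o(\varepsilon)$. With $\eta=\tau\varepsilon$ we get
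\[
\ang{Bv_k,v_k}\le\mathcal N_\eta(H)\,\eta^{-2}\|(H-i\eta)v_k\|^2\le(2+2\delta+o(1))\|v_k\|^2.
\]
So $\int a\,d\nu\le2\delta$ for every $\delta$, and the same holds for $-a$.
\end{proof}

For $\alpha=1/2$ this is the last assertion of Theorem~\ref{T2}.

\subsection{Proof of Theorems~\ref{T2} and~\ref{T3}}
On the energy space $(H^1/\mathbb C)\times L^2(\rho)$, with norm $E^{1/2}$, the flow of \eqref{wave} is a unitary group $e^{it\mathcal D}$ whose generator has compact resolvent. For an interval $I\subset(0,\infty)$, the range of $1_{\pm I}(\mathcal D)$ consists of the pairs $(u,\pm i\sqrt Lu)$ with $u$ in the range of $1_I(\sqrt L)$.

We use the following observation. Let $C$ be bounded and self-adjoint on the energy space. Suppose that $\|1_I(\mathcal D)C1_I(\mathcal D)\|\le\delta$ for all intervals $I$ of length $2\varpi$ outside $(-\lambda_0,\lambda_0)$, where $\lambda_0\ge\varpi$. If $f\in L^1(\mathbb R)$ has $\hat f$ supported in $(-\varpi,\varpi)$, and $U$ has frequency at least $\lambda_0$, then
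\begin{equation}\label{avg}
\Big|\int f(t)\ang{Ce^{it\mathcal D}U,e^{it\mathcal D}U}\,dt\Big|\le3\delta\|f\|_{L^1}\|U\|^2.
\end{equation}
To see this, decompose $U$ into spectral intervals of length $\varpi$. Only equal or adjacent intervals contribute to the integral.

Fix a Schwartz function $\Phi\ge0$ of integral one with $\hat\Phi$ supported in $(-1,1)$, and put $\Phi_\varpi(t)=\varpi\Phi(\varpi t)$.

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $C$ represent the form $E_a-E\int a\,dx/\operatorname{Vol}X$. By \eqref{packet} and Proposition~\ref{packets}, this form tends to zero on the normalized Cauchy data of any sequence of packets of widths $\varpi_k\to0$. So for every $\delta>0$, the hypothesis of \eqref{avg} holds for some $\varpi$ and $\lambda_0$. Apply \eqref{avg} with $f=T^{-1}1_{[0,T]}*\Phi_\varpi$. This function differs from $T^{-1}1_{[0,T]}$ by $\mathcal O(1/(\varpi T))$ in $L^1$, and the theorem follows.
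\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
By uniform approximation we may take $a$ smooth. Testing \eqref{wave} against $a\,\partial_t\bar u$ gives
\[
\frac d{dt}E_a=-2\Re\int\partial_t\bar u\;\nabla a\cdot\nabla u\;\rho\,dx.
\]
Let $C$ represent the right side. By \eqref{packet}, on the normalized Cauchy data of packets its limit points are of the form $\pm\int\xi(\nabla a)\,d\nu$.

Since $1-2\alpha>0$, Proposition~\ref{packets} applies to packets of any fixed width, and shows that these limits vanish. So the hypothesis of \eqref{avg} holds for \emph{every} $\varpi$ and $\delta$, once $\lambda_0$ is large. Taking for $f$ the convolution of $\Phi_\varpi$ with the indicator of the interval between $0$ and $t$, we get
\[
|E_a(t)-E_a(0)|\le(3\delta T+C_a/\varpi)E,\qquad|t|\le T.
\]
Choose $\varpi$ large and $\delta$ small.
\end{proof}

\subsection{Proof of Theorem~\ref{T4}}
We use the criterion of \cite{RTTT}. It states that a unitary group whose generator has compact resolvent is exactly observable through a bounded operator if and only if that operator is uniformly bounded below on the spectral subspaces of all intervals of some fixed length. Hence $\omega$ observes \eqref{wave} exactly when both of the following hold:
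\begin{enumerate}
\item[(a)] no eigenfunction of $L$ vanishes on $\omega$;
\item[(b)] no sequence of packets of widths $\varpi_k\to0$ tends to zero in $L^2(\omega)$.
\end{enumerate}
By Lemma~\ref{ucp}, (a) holds almost surely for all nonempty open $\omega$. It also holds for $\rho=1$.

(1) Let $\alpha>1/2$. Then \eqref{sigma} is bounded by a positive power of $h$. By Lemma~\ref{reduce} and \eqref{NCK}, $\Lambda^{-1}(H-P)\Lambda^{-1}$ is negligible. We have $\|\Lambda(P-ih)^{-1}\Lambda\|\le\zeta/h$ and $\|\Lambda(P-ih)^{-1}\|^2\le\zeta/h^2$. A Neumann series therefore gives, almost surely along $h=j^{-1/2}$,
\[
h\|(H-ih)^{-1}-(P-ih)^{-1}\|\to0.
\]
If $v$ is bounded and $Hv=o(h)$, then $v'=-ih(P-ih)^{-1}v$ satisfies $v'\approx v$ and $Pv'=ih(v'-v)=o(h)$. The same holds with $H$ and $P$ exchanged.

By \eqref{packet}, packets of widths tending to zero give vectors with $Hv=o(h)$. Conversely, if $\|v\|\asymp1$ and $Hv=o(h)$, then $u=e^{-\psi_0}Jv$ satisfies
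\[
\|(h^2L+1)^{-1/2}(h^2L-1)u\|=o(h).
\]
After normalization, $u$ is thus within $o(1)$ of a sequence of such packets. The same correspondence holds for $P$ and $\rho=1$. So (b) holds for $\rho$ exactly when it holds for $\rho=1$.

(2) Condition (b) follows from Theorem~\ref{T2}. For bounded damping, observability of the undamped equation through $a^{1/2}\partial_tu$ is equivalent to exponential decay of the energy \cite{Ha}.

(3) Choose a continuous $a\ge0$ that equals one on $\omega$ and vanishes on a ball. Take Cauchy data $(0,f_k)$ of unit energy, supported in that ball and tending weakly to zero. Their components below any fixed frequency tend to zero. By Theorem~\ref{T3}, $E_a(t)\to0$ uniformly on $[0,T]$, so \eqref{obs} fails. \qed

\appendix
\section{Unique continuation}

The classical unique continuation theorem does not apply to H\"older coefficients when $n\ge3$. The following substitute is sufficient here.

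\begin{lem}\label{ucp}
For the field \eqref{field}, almost surely no eigenfunction of $L$ vanishes on a nonempty open set.
\end{lem}

\begin{proof}
It suffices to treat one ball $\omega$ from a countable base. The compact operator $R_\psi=(1+L)^{-1}$ on real $L^2(X)$ depends analytically on $\psi\in\mathcal C^0(X;\mathbb R)$.

Let $s$ be an eigenvalue of $R_{\psi_*}$, of multiplicity $m$. There are a ball $\mathcal U$ about $\psi_*$ and an open interval $I\ni s$ such that the spectral subspace of $R_\psi$ for $I$ has a basis $u_1(\psi),\dots,u_m(\psi)$ that is analytic on $\mathcal U$. Countably many sets $\mathcal U\times I$ cover all pairs $(\psi_*,s)$. On $\mathcal U$ put
\[
F(\psi)=\det\Big(\sum_{k=0}^{m-1}\int_\omega(R_\psi^ku_i)(R_\psi^ku_j)\,dx\Big)_{i,j}.
\]
By the Cayley--Hamilton theorem, $F(\psi)=0$ exactly when the span of the $u_i$ contains a nonzero invariant subspace of functions vanishing on $\omega$. This happens exactly when an eigenfunction of $R_\psi$ with eigenvalue in $I$ vanishes on $\omega$. For smooth $\psi$, classical unique continuation excludes it. So the analytic function $F$ is not identically zero.

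The $e_j$ span a dense subspace of $\mathcal C^0(X)$. At each zero of $F$, some iterated derivative of $F$ in the directions $e_j$ is therefore nonzero. The zero set is thus covered by the countably many sets $\{F'=0,\ \partial_{e_j}F'\ne0\}$, where $F'$ is $F$ or one of these derivatives. Such a set meets every line parallel to $e_j$ in a countable set. Conditioning on the $g_i$ with $i\ne j$ shows that it has probability zero.
\end{proof}

\end{document}
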